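\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}

\newcommand{\La}{\Lambda}
\newcommand{\wh}{\widehat}
\newcommand{\DM}{DM^{\mathrm{eff}}}
\newcommand{\iso}{\buildrel{\sim}\over{\longrightarrow}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\colim}{colim}

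\newtheorem{Th}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[pr]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{On the derived category of mixed $2$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field and $m$ an integer invertible in $k$. We prove that the DG category of Voevodsky motives with coefficients in $\bZ/m$ generated by varieties of dimension at most $2$ is the bounded derived DG category of an exact category of homological dimension at most $2$. Its closure under direct sums is the derived category of a Grothendieck abelian category, on which the \'etale realization is exact. The bound on the dimension is sharp: over a number field, motives of threefolds have no such description compatible with Artin vanishing. With integral coefficients, over a subfield of $\bC$, we prove the $K(\pi,1)$ property for motives of surfaces and show that the only remaining obstruction is a vanishing conjecture with rational coefficients.
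\end{abstract}

\maketitle

\section{Main results}\label{mr}

Let $k$ be a perfect field. Voevodsky's triangulated category of motives over $k$ (\cite{v1}) was built to play the part of the derived category of mixed motives predicted by Beilinson (\cite{be}, \S 5.10). To show that it is a derived category, one has to find a generating subcategory, closed under extensions, with two properties. There should be no morphisms of negative degree between its objects (the vanishing property), and every morphism of positive degree should be a composition of morphisms of degree one (the $K(\pi,1)$ property). With integral or finite coefficients one should look for an exact subcategory rather than an abelian one (\cite{v1}, Prop. 4.3.8; \cite{p}, Introduction).

Such a description has a practical value. By a theorem of Vologodsky (\cite{vo1}), a DG functor on the derived category of an exact category is determined by its $H^0$, provided that its negative cohomology vanishes and its positive cohomology is effaceable. That theorem was proved in order to compare realizations of motives (\cite{vo2}). It applies to motives of curves, because these do form a derived category, that of Deligne's $1$-motives. This is due to Voevodsky and Orgogozo (\cite{o}) for rational coefficients and to Barbieri-Viale and Kahn (\cite{bk}) for \'etale motives; see \cite{ab} for the categories with infinite sums.

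The aim of this paper is to take the next step and treat surfaces. With finite coefficients we obtain an unconditional result, and we show that it does not extend to threefolds. We work in the Nisnevich topology, so our motives compute Chow groups modulo $m$ and do not reduce to Galois modules.

Let $\La=\bZ/m$, where $m\geq 2$ is invertible in $k$, and let $\DM=\DM(k,\La)$ be the unbounded category of effective motives. Denote by $\cD_d\subset \DM$ the thick subcategory generated by the motives $M(X)$ of smooth varieties of dimension at most $d$, and by $\wh\cD_d$ the localizing subcategory with the same generators. The category $\cD_d$ has a duality
$$D(M)=M^{\vee}(d).$$
We write $h_j(M)$ for the homology sheaves of a motive $M$. By Suslin's rigidity theorem, the stalk $h_j(M)(\bar k)$ is the $j$-th homology of the \'etale realization of $M$. Consider the following condition on $M$:
\begin{equation}\label{pos}
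h_j(M)=0 \ \text{ for } j<-d, \qquad\qquad h_j(M)(\bar k)=0 \ \text{ for } j<0 .
\end{equation}
Define $\cE_d\subset\cD_d$ to be the full subcategory of those $M$ for which both $M$ and $D(M)$ satisfy (\ref{pos}). It contains $\La,\La(1),\dots,\La(d)$ and the motives of finite extensions of $k$. The \'etale realization of each of its objects is concentrated in degree $0$. We call the objects of $\cE_2$ {\it mixed $2$-motives}. A sequence $A'\to A\to A''$ of such objects will be called exact if it is part of a distinguished triangle.

\begin{Th}\label{bounded} Let $k$ be a perfect field and $m$ an integer invertible in $k$.
\begin{enumerate}
\item The category $\cE_2$ is an idempotent complete exact category, $D$ is an exact duality on it, and $\Ext^i_{\cE_2}=0$ for $i>2$.
\item The embedding $\cE_2\subset \cD_2$ extends to an equivalence
$$D^b(\cE_2)\iso \cD_2 ,$$
which comes from a quasi-equivalence of DG categories. Every DG enhancement of the triangulated category $\cD_2$ is quasi-equivalent to $D^b_{dg}(\cE_2)$.
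\item {\rm (Artin vanishing.)} Let $X$ be a smooth affine variety of pure dimension $n\leq 2$. Then $M(X)$ is represented by a complex of mixed $2$-motives placed in homological degrees $0,\dots,n$, and the motive with compact support $M^c(X)$ by a complex placed in degrees $n,\dots,2n$.
\end{enumerate}
\end{Th}

In particular, the groups $H^i(X,\La(n))$, for $X$ smooth of dimension at most $2$ and $n\leq 2$, are hyper-Ext groups in $\cE_2$. This includes all the Chow groups of $X$ modulo $m$. Combining Theorem \ref{bounded} with (\cite{vo1}, Theorem 1) we get the following rigidity property of realizations.

\begin{cor}\label{real} Let $m$ be prime and let $\cB$ be a small abelian $\La$-linear category. Let $\cF,\cG$ be DG quasi-functors from $\cD_2$ to $D^b_{dg}(\cB)$ such that the functors $H^i\cF,\, H^i\cG:\cE_2\to\cB$ are zero for $i<0$ and effaceable for $i>0$. Then $\cF$ is the right derived DG quasi-functor of $H^0\cF$, and every morphism $H^0\cF\to H^0\cG$ comes from a unique morphism $\cF\to\cG$. In particular, the \'etale realization on $\cD_2$ is determined, as a DG quasi-functor, by the exact functor $A\mapsto h_0(A)(\bar k)$ from $\cE_2$ to finite Galois modules.
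\end{cor}

If infinite sums are allowed, the exact category can be replaced by an abelian one. Let $\cM_2$ be the Grothendieck abelian category of left exact contravariant functors from $\cE_2$ to $\La$-modules.

\begin{Th}\label{unbounded} There is an equivalence
$$\wh\cD_2\iso D(\cM_2)$$
which restricts to the Yoneda embedding on $\cE_2$. A motive $M\in\wh\cD_2$ corresponds to a complex with no homology in negative degrees if and only if it satisfies (\ref{pos}) with $d=2$. The \'etale realization is $t$-exact for the resulting $t$-structure on $\wh\cD_2$.
\end{Th}

\begin{rem} We do not claim that this $t$-structure restricts to $\cD_2$. Also, the realization need not be faithful on $\cE_2$. If $\mu_m\subset k$, the fiber of the Bott morphism $\La\to\La(1)$ is a nonzero mixed $2$-motive whose realization is zero.
\end{rem}

\begin{rem} With rational coefficients, Ayoub (\cite{ay}) constructed an abelian category of mixed $2$-motives by modifying the homotopy $t$-structure. As far as I know, no analogue of Theorem \ref{unbounded} has been proved for it. With finite coefficients, Positselski (\cite{p}) studied the exact categories of Tate and Artin--Tate motives. There the vanishing property follows from the Beilinson--Lichtenbaum conjecture, now a theorem, and we use it in the same way. The $K(\pi,1)$ property for his categories is a Koszulity conjecture. It involves all weights, and our results do not settle it.
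\end{rem}

In higher dimensions the $K(\pi,1)$ property still holds, but the vanishing property does not.

\begin{Th}\label{higher}
\begin{enumerate}
\item For every $d\geq 2$ the subcategory $\cE_d$ generates $\cD_d$ as a triangulated category. For $A,B\in\cE_d$, the group $\Hom(A,B[i])$ is zero unless $2-d\leq i\leq d$. If $i\geq 1$, each of its elements is a composition of $i$ morphisms of degree one between objects of $\cE_d$.
\item Assume that there is a nonsplit cyclic algebra over $k$ of prime degree dividing $m$; for instance, let $k$ be a number field. Then there are a smooth affine threefold $X$ and a smooth affine curve $Y$ with
$$\Hom(M^c(X),M(Y)[1])\neq 0 .$$
Hence, for $d\geq 3$, there is no equivalence between $\cD_d$ and the bounded derived category of any exact category for which part (3) of Theorem \ref{bounded} holds for all $n\leq 3$.
\end{enumerate}
\end{Th}

\begin{rem} The idea of defining mixed motives with torsion coefficients as the intersection of a positive and a negative class, governed by Artin vanishing, appears in Bondarko's preprint \cite{bo1}. The vanishing property was proposed there in all dimensions, but the argument turned out to have a gap. Theorem \ref{higher} shows that over a general field this property is false. I do not know what happens for threefolds over an algebraically closed field, or whether $\cD_3$ is the derived category of an exact category that violates Artin vanishing.
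\end{rem}

Finally, we consider integral coefficients. Let $k\subset\bC$ and define $\cD_2(\bZ)\subset\DM(k,\bZ)$ as above. Define $\cE_2(\bZ)$ by using, in the second half of (\ref{pos}), the homology of the Betti realization in place of $h_j(M)(\bar k)$.

\begin{Th}\label{integral}
\begin{enumerate}
\item The subcategory $\cE_2(\bZ)$ generates $\cD_2(\bZ)$ and has the $K(\pi,1)$ property. For $A,B\in\cE_2(\bZ)$, the group $\Hom(A,B[i])$ is zero for $i>2$ and is a $\bQ$-vector space for $i<0$.
\item Assume that $DM_{gm}(k,\bQ)$ has a $t$-structure for which the Betti realization is $t$-exact, and that this realization is conservative. Then Theorem \ref{bounded} holds with integral coefficients.
\end{enumerate}
\end{Th}

The hypothesis in (2) is the usual conjecture on rational motives, and it is open. All the other statements above are unconditional.

The main ingredient of the proofs is Lemma \ref{key}, which says that every object of $\cD_d$ satisfying (\ref{pos}) can be covered by an object of $\cE_d$. The usual difficulty with the $K(\pi,1)$ property is that it cannot be checked on generators, because killing one extension class creates new ones (see \cite{p}). We avoid this by covering an arbitrary motive at once, as in the CW approximation of a space. The top cell is an affine variety, as in the cellular filtrations of Beilinson and Nori. With finite coefficients all the other cells can be taken to be motives of finite extensions of $k$, by the rigidity theorem.

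{\bf Notation.} Complexes are graded homologically unless the index is written as a superscript. A motive $M\in\DM$ is called {\it connective} if $h_j(M)=0$ for $j<0$. The fiber of a morphism is its cone shifted by $[-1]$. Varieties need not be connected or equidimensional, and for a finite extension $L/k$ we write $M(L)$ for $M(\Spec L)$. For DG categories, quasi-functors and DG quotients we follow \cite{dri} and \cite{vo1}; a DG category over $\La$ is replaced by a flat resolution before a quotient is taken. For the DG structure on motives see \cite{bv}.

\section{Proofs}\label{proofs}

We shall use the following known results.

\begin{enumerate}[(F1)]
\item (\cite{v1}, \cite{v2}, \cite{mvw}, \cite{bv}.) The category $\DM$ is a full subcategory of the category of all motives, and $\Hom(M(X)[j],M)=H^{-j}_{Nis}(X,M)$. The sheaves $h_j$ are the homology objects of a $t$-structure whose heart consists of the homotopy invariant Nisnevich sheaves with transfers. The connective motives are generated by the $M(X)$ under sums, extensions and $[1]$. They are closed under tensor products and include $\La(1)[1]$. For $F$ in the heart and $j>0$ one has $H^j_{Nis}(\bG_m^d,F)=0$. As $\La(d)[d]$ is a summand of $M(\bG_m^d)$, this gives
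\begin{equation}\label{gm}
\Hom(\La(d)[d],N[j])=0 \quad\text{for $N$ connective and } j>0 .
\end{equation}

\item (\cite{v1}, \S 4; in positive characteristic, \cite{bo2} and \cite{ke}, \S 5.5.) The thick subcategory $\cD_d$ is generated by smooth projective varieties of dimension at most $d$. Thus its objects are dualizable and it is stable under $D$. For $X$ smooth of pure dimension $n$, the motive $M^c(X)$ is connective and is isomorphic to $M(X)^{\vee}(n)[2n]$.

\item (Rigidity: \cite{sv1}; \cite{mvw}, Lectures 7--10; \cite{cd}, \S 4.5.) \'Etale sheafification defines a tensor triangulated functor $\omega$ from $\DM$ to the derived category of discrete Galois modules over $\La$. This is the \'etale realization. It satisfies $\omega(\La(1))=\mu_m$, the complex $\omega(M(X))$ is dual to $R\Gamma_{\text{\'et}}(X_{\bar k},\La)$, and
\begin{equation}\label{stalk}
H_j\,\omega(M)=h_j(M)(\bar k)=\colim_{L}\ \Hom(M(L)[j],M),
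\end{equation}
where $L$ runs over the finite extensions of $k$ in $\bar k$. For $M\in\cD_d$ these groups are finite.

\item (The Beilinson--Lichtenbaum conjecture: \cite{sv2}, \cite{gl}, \cite{v3}.) Let $\alpha$ be the morphism from the \'etale site to the Nisnevich site. The cone of $\La(d)\to R\alpha_*\mu_m^{\otimes d}$ has $h_j=0$ for $j\geq -d$. Except in Theorem \ref{higher}(1) we need only the case $d=2$, which rests on the Merkurjev--Suslin theorem.
\end{enumerate}

{\bf Proof of Theorem \ref{bounded}.} Most of the argument works for any $d\geq 2$. Let $\cP\subset\cD_d$ be the class of objects satisfying (\ref{pos}) and put $\cQ=D(\cP)$, so that
$$\cE_d=\cP\cap\cQ .$$
Both classes are closed under extensions and direct summands, and
$$\cP[1]\subset\cP,\qquad \cQ[-1]\subset\cQ .$$

\begin{lm}\label{examples} Let $X$ be smooth of pure dimension $n\leq d$. Then $M(X)\in\cP$ and $M^c(X)[-2n]\in\cQ$. If $X$ is affine, then also $M^c(X)[-n]\in\cP$ and $M(X)[-n]\in\cQ$. Every object of $\cD_d$ lies in $\cP[-a]\cap\cQ[a]$ for large $a$.
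\end{lm}
\begin{proof}
By (F2),
$$D(M^c(X)[-2n])=M(X)(d-n),\qquad D(M(X)[-n])=M^c(X)(d-n)[-n].$$
The motives $M(X)$, $M^c(X)$ and $\La(d-n)[d-n]$ are connective. This gives the first half of (\ref{pos}) in all four cases. The second half is clear for $M(X)$ and its twists. The realization of $M^c(X)[-n]$ is a twist of $R\Gamma_{\text{\'et}}(X_{\bar k},\La)[n]$, which for affine $X$ has no negative homology by Artin's theorem. Finally, the objects that lie in $\cP[-a]\cap\cQ[a]$ for large $a$ form a thick subcategory, and it contains the motives of smooth projective varieties of dimension at most $d$.
\end{proof}

In particular $M(L)\in\cE_d$ for every finite extension $L/k$.

\begin{lm}\label{vanish}
\begin{enumerate}
\item If $A\in\cQ$ and $B\in\cP$, then $\Hom(A,B[i])=0$ for $i>d$.
\item If $A\in\cP$ and $B\in\cQ$, then $\Hom(A,B[i])=0$ for $i\leq 1-d$.
\end{enumerate}
\end{lm}
\begin{proof}
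(1) The motive $N=D(A)[d]\otimes B[d]$ is connective, and
$$\Hom(A,B[i])=\Hom(\La(d),D(A)\otimes B[i])=\Hom(\La(d)[d],N[i-d]).$$
Apply (\ref{gm}).

(2) The motive $N=A[d]\otimes D(B)[d]$ is connective, the complex $\omega(N)$ has no homology in degrees below $2d$, and
$$\Hom(A,B[i])=\Hom(N,\La(d)[j]),\qquad j=i+2d\leq d+1 .$$
Let $C$ be the cone in (F4). By adjunction and (F3) we have an exact sequence
$$\Hom(N,C[j-1])\to \Hom(N,\La(d)[j])\to\Hom(\omega(N),\mu_m^{\otimes d}[j]).$$
As $j-1\leq d$, the motive $C[j-1]$ has homology sheaves only in negative degrees, so the first group is zero. The last group is zero because $j\leq d+1<2d$.
\end{proof}

We turn to the $K(\pi,1)$ property. Let us say that a sheaf {\it vanishes in dimension $\leq d$} if it is zero on all smooth varieties of dimension at most $d$. Suppose that all the sheaves $h_j(M)$ of a motive $M\in\DM$ have this property. Then $M$ is acyclic on the small Nisnevich site of each such variety $X$, so $\Hom(M(X)[j],M)=0$ for all $j$. Therefore
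\begin{equation}\label{orth}
\Hom(N,M)=0\quad\text{for every } N\in\wh\cD_d .
\end{equation}

\begin{lm}\label{top} Let $N\in\cD_d$ be connective. There are a smooth affine variety $X$ of dimension at most $d$ and a morphism $M(X)\to N$ which is surjective on $h_0$.
\end{lm}
\begin{proof}
Let $\{M(U_s)\to N\}$ be the set of all morphisms to $N$ from motives of smooth affine varieties of dimension at most $d$, and put
$$N'=\cone\Big(\bigoplus_s M(U_s)\to N\Big).$$
This is a connective object of $\wh\cD_d$, and $h_0(N')$ is the cokernel of the map $\bigoplus_s h_0(M(U_s))\to h_0(N)$. The sheaf $h_0(N)$ is associated with the presheaf $U\mapsto \Hom(M(U),N)$. So a section of $h_0(N)$ over a variety of dimension at most $d$ is given, locally, by one of our morphisms. It follows that $h_0(N')$ vanishes in dimension $\leq d$. By (\ref{orth}), the truncation morphism $N'\to h_0(N')$ is zero. It induces the identity on $h_0$, whence $h_0(N')=0$.

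For a finite set $I$ of indices, let $F_I$ be the cokernel of $\bigoplus_{s\in I}h_0(M(U_s))\to h_0(N)$. We have shown that $\colim F_I=0$. The functor $\Hom(N,-)$ commutes with filtered colimits in the heart. Indeed, this is true for the objects $M(X)[j]$, because Nisnevich cohomology commutes with filtered colimits, and hence for the thick subcategory that they generate. So the canonical morphism $N\to F_I$ is zero for some $I$. As it is surjective on $h_0$, we get $F_I=0$. Take $X=\coprod_{s\in I}U_s$.
\end{proof}

\begin{lm}\label{cells} Let $f:S\to N$ be a morphism in $\DM$. Assume that $S\in\cD_d$, that $S[d]$ is connective, and that $\omega(N)$ has no negative homology. Then $f$ factors through an object $A\in\cP$. If $S\in\cQ$, one can take $A\in\cE_d$.
\end{lm}
\begin{proof}
If $\omega(S)$ has no negative homology, take $A=S$. Otherwise let $j$ be the least integer with $H_j\,\omega(S)\neq0$, so that $-d\leq j<0$. This group is finite. By (\ref{stalk}), its elements are represented by morphisms $g_1,\dots,g_r:M(L)[j]\to S$ for some finite extension $L$. Since $H_j\,\omega(N)=0$, we can enlarge $L$ so that $fg_1=\dots=fg_r=0$. Then $f$ factors through
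$$S'=\cone\big(M(L)^{\oplus r}[j]\to S\big).$$
The complex $\omega(S')$ has no homology in degrees $\leq j$. The object $S'$ is an extension of $M(L)^{\oplus r}[j+1]$ by $S$, so $S'[d]$ is connective. Since $j+1\leq 0$, we have $M(L)[j+1]\in\cQ$; hence $S'\in\cQ$ if $S\in \cQ$. Replace $S$ by $S'$ and repeat. The process ends after at most $d$ steps.
\end{proof}

\begin{lm}\label{key} For every $N\in\cP$ there is a morphism $A\to N$, with $A\in\cE_d$, whose fiber lies in $\cP$.
\end{lm}
\begin{proof}
Lemma \ref{top}, applied to $N[d]$, gives a morphism $M(X)[-d]\to N$ which is surjective on $h_{-d}$, with $X$ smooth affine of dimension at most $d$. By (\ref{stalk}) there is a morphism $M(L)^{\oplus r}\to N$ which is surjective on $H_0\,\omega$. Put
$$S=M(X)[-d]\oplus M(L)^{\oplus r}.$$
Then $S[d]$ is connective, and $S\in\cQ$ by Lemma \ref{examples}. By Lemma \ref{cells}, the morphism $S\to N$ factors through some $A\in\cE_d$. The morphism $A\to N$ is again surjective on $h_{-d}$ and on $H_0\,\omega$. As $A$ and $N$ satisfy (\ref{pos}), the long exact sequences show that the fiber does too.
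\end{proof}

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $A,B\in\cE_d$ and $u\in\Hom(A,B[i])$, where $i\geq1$. There is a distinguished triangle $K\to A'\stackrel{p}{\to}A\to K[1]$ with $K,A'\in\cE_d$ and $up=0$.
\item Let $N\in\cP\cap\cQ[n]$, where $n\geq 1$. There is a distinguished triangle $N_1\to A\to N\to N_1[1]$ with $A\in\cE_d$ and $N_1\in\cP\cap\cQ[n-1]$.
\item The subcategory $\cE_d$ generates $\cD_d$ as a triangulated category.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The fiber $N$ of $u$ is an extension of $A$ by $B[i-1]$, so $N\in\cP$. Choose $A'\to N$ as in Lemma \ref{key}, with fiber $F\in\cP$, and let $p$ be the composition $A'\to N\to A$. Then $up=0$. By the octahedron axiom, the fiber $K$ of $p$ is an extension of $B[i-1]$ by $F$, so $K\in\cP$. It is also an extension of $A'$ by $A[-1]$, so $K\in\cQ$.

(2) Take $A\to N$ from Lemma \ref{key}. Its fiber $N_1$ lies in $\cP$. It is an extension of $A$ by $N[-1]$, and both of these lie in $\cQ[n-1]$.

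(3) By Lemma \ref{examples}, a shift of any object lies in $\cP\cap\cQ[n]$ for some $n\geq 0$. Use (2) and induction on $n$.
\end{proof}

The next lemma is the standard recognition principle for derived categories (\cite{bbd}, \S 3.1; \cite{kv}; \cite{p}, Appendices A and D; \cite{ls}). We include the proof because we need its DG form.

\begin{lm}\label{recog} Let $\cC$ be a pretriangulated DG category, and let $\cE$ be an essentially small, idempotent complete exact category embedded in $Ho\,\cC$ as a full additive subcategory. Assume that:
\begin{enumerate}[(a)]
\item every short exact sequence of $\cE$ is part of a distinguished triangle;
\item $\Hom_{Ho\,\cC}(A,B[i])=0$ for $A,B\in\cE$ and $i<0$;
\item for $A,B\in\cE$ and $i>0$, every morphism $A\to B[i]$ is killed by an admissible epimorphism $A'\to A$.
\end{enumerate}
Then the embedding extends to a DG quasi-functor $D^b_{dg}(\cE)\to\cC$ which is fully faithful on the homotopy categories.
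\end{lm}
\begin{proof}
Let $\cC_{\cE}\subset\cC$ be the full DG subcategory on the objects of $\cE$. Truncating its complexes of morphisms, we get DG functors
$$\cE\longleftarrow\tau^{\leq0}\cC_{\cE}\longrightarrow\cC ,$$
and the first one is a quasi-equivalence by (b). Passing to pretriangulated hulls gives a quasi-functor $C^b_{dg}(\cE)\to\cC$. Let $K\to A'\stackrel{p}{\to}A$ be a short exact sequence. As $\Hom(K[1],A)=0$, there is only one morphism $\cone(K\to A')\to A$ in $Ho\,\cC$ that extends $p$, and by (a) it is an isomorphism. So our quasi-functor kills short exact sequences, and hence all bounded acyclic complexes. It therefore factors through the DG quotient $D^b_{dg}(\cE)$. Let $r:D^b(\cE)\to Ho\,\cC$ be the induced functor.

It is enough to show that $r$ is bijective on $\Hom(A,B[i])$ for $A,B\in\cE$. This is clear for $i\leq0$. Let $i>0$ and argue by induction. For a short exact sequence as above, let $\partial:A\to K[1]$ be the boundary morphism in $D^b(\cE)$. By (c), any morphism $A\to B[i]$ in $Ho\,\cC$ has the form $v\circ r(\partial)$ for a suitable sequence and some $v:K[1]\to B[i]$. By induction $v$ is in the image of $r$, which proves surjectivity. Any morphism $u:A\to B[i]$ in $D^b(\cE)$ is a Yoneda product, so it has the form $w\circ\partial$. If $r(u)=0$, then $r(w)$ factors through $K[1]\to A'[1]$. By induction so does $w$, and $u=0$.
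\end{proof}

Now let $d=2$. By Lemma \ref{vanish}(2), there are no morphisms of negative degree between objects of $\cE_2$. A full additive subcategory of a triangulated category which has this property and is closed under extensions is an exact category, with the exact sequences described in \S\ref{mr} (\cite{p}, \S A.8; \cite{ls}, \S 2). The category $\cE_2$ is closed under direct summands in $\DM$, so it is idempotent complete. It is stable under the triangulated duality $D$.

Let $\cC$ be any DG enhancement of $\cD_2$. Condition (c) of Lemma \ref{recog} is Corollary \ref{cor}(1). So we get a fully faithful quasi-functor $D^b_{dg}(\cE_2)\to\cC$, which is essentially surjective by Corollary \ref{cor}(3). This proves part (2). The vanishing of $\Ext^i_{\cE_2}$ for $i>2$ now follows from Lemma \ref{vanish}(1), and part (1) is proved.

For part (3), we claim that every $N\in\cP\cap\cQ[n]$ is represented by a complex placed in degrees $0,\dots,n$. This is clear for $n=0$. For $n>0$, Corollary \ref{cor}(2) and induction show that $N$ is the cone of a morphism $C_{\bullet}\to A$ in $D^b(\cE_2)$, where $A\in\cE_2$ and $C_{\bullet}$ is placed in degrees $0,\dots,n-1$. Since negative Ext groups vanish,
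$$\Hom_{D^b(\cE_2)}(C_{\bullet},A)=\ker\big(\Hom(C_0,A)\to\Hom(C_1,A)\big).$$
So this morphism is a map of complexes, and the claim follows. By Lemma \ref{examples} the claim applies to $M(X)$ and to $M^c(X)[-n]$. This completes the proof of Theorem \ref{bounded}.

Corollary \ref{real} is Theorem 1 of \cite{vo1} for the exact category $\cE_2$. The flatness hypothesis of that theorem holds because $\La$ is a field.

{\bf Proof of Theorem \ref{unbounded}.} We recall the properties of the Yoneda embedding $\cE_2\to\cM_2$ (\cite{bu}, Appendix A). It is exact and fully faithful, and the objects of $\cE_2$ generate $\cM_2$. For $A\in\cE_2$, the functor $\Hom(A,-)$ commutes with direct sums. For every epimorphism $G\to A$ in $\cM_2$, some admissible epimorphism $A'\to A$ of $\cE_2$ factors through $G$.

It follows that, for $F\in\cM_2$ and $i>0$, each class in $\Ext^i_{\cM_2}(A,F)$ is killed by an admissible epimorphism $A'\to A$. This has two consequences. First, by Lemma \ref{recog}, the quasi-functor $D^b_{dg}(\cE_2)\to D_{dg}(\cM_2)$ is fully faithful. Second, by induction on $i$, each class in $\Ext^i_{\cM_2}(A,F)$ is a composition
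$$A\longrightarrow K[i]\stackrel{\phi[i]}{\longrightarrow}F[i],\qquad K\in\cE_2,\quad \phi:K\to F .$$
Thus $\Ext^i_{\cM_2}(A,-)$ is zero for $i>2$, by Theorem \ref{bounded}(1). It also commutes with direct sums, because a morphism from $K$ to a direct sum factors through a finite subsum.

A left exact functor of finite cohomological dimension on $\cM_2$ has its derived functor computed by any complex of acyclic objects, bounded or not (\cite{st}, Tag 07K7). A direct sum of injective objects is acyclic for $\Hom(A,-)$, by the above. Hence $R\Hom(A,-)$ commutes with direct sums on $D(\cM_2)$; that is, $A$ is compact. A complex with nonzero homology receives a nonzero morphism from a shift of an object of $\cE_2$. So $D(\cM_2)$ is compactly generated by $D^b(\cE_2)$. On the other hand, $\wh\cD_2$ is compactly generated by $\cD_2$. By Theorem \ref{bounded} and Keller's theorem (\cite{k}, \S 4), both categories are equivalent to the derived category of DG modules over $D^b_{dg}(\cE_2)$, compatibly with the embeddings of $\cE_2$. From now on we identify them.

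Let $\wh\cP\subset\wh\cD_2$ be the class of objects satisfying (\ref{pos}). It contains $\cE_2$ and is closed under direct sums and cones. A complex over $\cM_2$ with no negative homology has a resolution, placed in nonnegative degrees, whose terms are direct sums of objects of $\cE_2$. This resolution is the homotopy colimit of its stupid truncations, so it lies in $\wh\cP$.

Conversely, let $M\in\wh\cP$ and let $M'=\cone(\tau_{\geq0}M\to M)$, where $\tau$ is the truncation in $D(\cM_2)$. We must show that $M'=0$. By the previous paragraph $M'\in\wh\cP$. We have $\Hom(A,M')=0$ for all $A\in\cP$, since $A$ is represented by a complex placed in nonnegative degrees. Let $U$ be smooth of dimension at most $2$, and let $j\geq-2$. By Lemma \ref{cells}, every morphism $M(U)[j]\to M'$ factors through an object of $\cP$, and so is zero. Hence $h_j(M')$ vanishes in dimension $\leq2$ for $j\geq-2$. For $j<-2$ this sheaf is zero by (\ref{pos}). Now (\ref{orth}) gives $\Hom(M',M')=0$, as required.

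In particular, $\omega$ takes complexes with no negative homology to complexes with no negative homology. If $M\in D(\cM_2)$ has no positive homology, then $\Hom(M(L)[j],M)=0$ for $j>0$, because $M(L)\in\cE_2$. By (\ref{stalk}), $\omega(M)$ has no positive homology either. So $\omega$ is $t$-exact.

{\bf Proof of Theorem \ref{higher}.} Part (1) follows from Lemma \ref{vanish} and Corollary \ref{cor}. Indeed, in the notation of Corollary \ref{cor}(1), the morphism $u$ factors through $A\to K[1]$, and one proceeds by induction on $i$.

For part (2), we are given a prime $\ell$ dividing $m$, a cyclic extension $L/k$ of degree $\ell$ with generator $\sigma$, and an element $b\in k^{\times}$ which is not a norm from $L$. In particular $k$ is infinite.

\begin{lm}\label{surface} There is a smooth surface $S\subset\bP^3_k$, with hyperplane class $h$, and a class $\lambda\in\Pic(S)$ which becomes divisible by $m$ over $L$ but does not lie in $m\Pic(S)+\bZ h$.
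\end{lm}
\begin{proof}
For linear forms $u,v$ in $x_0,\dots,x_3$ with coefficients in $L$, let $S$ be given by
$$\Nm_{L/k}(u)=b\,\Nm_{L/k}(v).$$
The pairs $(u,v)$ are the $k$-points of an affine space. Its $\bar k$-points are arbitrary collections of linear forms $u_1,\dots,u_\ell,v_1,\dots,v_\ell$, for which the equation reads $\prod u_i=b\prod v_i$. Smoothness is an open condition. It holds for $u_i=x_0-\zeta^ix_1$ and $v_i=x_2-\zeta^ix_3$, where $\zeta$ is a primitive $\ell$-th root of unity. As $k$ is infinite, we can choose $u,v$ so that $S$ is a smooth surface of degree $\ell$. The surface $S_{\bar k}$ is simply connected, so $\Pic(S_L)\subset\Pic(S_{\bar k})$ has no $m$-torsion. Also, $S_L$ contains a line on which $u=v=0$.

The function $f=u/v$ on $S_L$ has norm $b$, so its divisor has norm zero. The group of divisors on $S_L$ is a permutation module over $\langle\sigma\rangle$. Hence $\dv f=\sigma\Delta-\Delta$ for some divisor $\Delta$, and the class $\delta\in\Pic(S_L)$ of $\Delta$ is invariant under $\sigma$. This class does not come from $\Pic(S)$. Otherwise we would have $\Delta=\Delta_0+\dv g$ with $\Delta_0$ invariant, so $f=c\,\sigma(g)/g$ with $c\in L^{\times}$, and $b=\Nm_{L/k}(c)$.

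The class $\ell\delta=\sum_i\sigma^i\delta$ does come from $\Pic(S)$. So there is $\lambda\in\Pic(S)$ with $\lambda_L=m\delta$. Suppose that $\lambda=m\lambda'+eh$ with $\lambda'\in\Pic(S)$ and $e\in\bZ$. Then $m(\delta-\lambda'_L)=eh$. Intersecting with the line, we see that $m$ divides $e$. Therefore $\delta=\lambda'_L+(e/m)h$ comes from $\Pic(S)$, a contradiction.
\end{proof}

Put $X=\bP^3\setminus S$. For a smooth variety $V$ we have $\Hom(M(V),\La(1)[2])=\Pic(V)/m$. So the localization triangle $M(S)\to M(\bP^3)\to M^c(X)$ gives an injection
$$\Pic(S)/(m\Pic(S)+\bZ h)\hookrightarrow\Hom(M^c(X),\La(1)[3]).$$
Let $\xi$ be the image of $\lambda$. It is nonzero, and its pullback to $L$ is zero. Since $M(L)$ is self-dual, the latter means that $\xi$ is killed by the morphism $\La(1)[3]\to M(L)(1)[3]$ obtained from the dual of $M(L)\to\La$.

Embed $\Spec L$ in $\bP^1$ as a closed point, and let $Y$ be its complement. Dualizing the triangle $M(L)\to M(\bP^1)\to M^c(Y)$, we get a triangle
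$$M(Y)\longrightarrow M(\bP^1)\stackrel{\gamma}{\longrightarrow}M(L)(1)[2].$$
Let $\iota:\La(1)[2]\to M(\bP^1)$ be the split monomorphism dual to $M(\bP^1)\to\La$. Then $\gamma\iota$ is dual to $M(L)\to\La$. So the morphism $\iota[1]\circ\xi:M^c(X)\to M(\bP^1)[1]$ is nonzero and is killed by $\gamma[1]$. It lifts to a nonzero morphism $M^c(X)\to M(Y)[1]$.

Suppose that $\cD_d$ were the bounded derived category of an exact category, with Artin vanishing for $X$ and $Y$. Then $M^c(X)$ would be a complex placed in degrees $\geq3$, and $M(Y)[1]$ a complex placed in degrees $\leq2$. There are no nonzero morphisms from the first kind of complex to the second, since negative Ext groups vanish. This contradiction proves Theorem \ref{higher}.

{\bf Proof of Theorem \ref{integral}.} We now take $\La=\bZ$ and $d=2$. Let $\omega_B:\DM(k,\bZ)\to D(\bZ)$ be the Betti realization (\cite{le}). It is a tensor triangulated functor which commutes with sums and takes $M(X)$ to the singular chain complex of $X(\bC)$. In particular, it takes connective motives to complexes with no negative homology. For geometric $M$, the complex $\omega_B(M)\otimes^L\bZ/m$ is the \'etale realization of the reduction of $M$ modulo $m$ (\cite{sv1}). We write $H_j(M)=H_j\,\omega_B(M)$, and define $\cP$ and $\cQ=D(\cP)$ using these groups.

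Facts (F1) and (F2) hold over $\bZ$. So Lemmas \ref{vanish}(1) and \ref{top} remain valid. Lemma \ref{examples} remains valid too, with the Andreotti--Frankel theorem in place of Artin's. Lemma \ref{cells} is no longer available, since Betti homology classes need not come from motives of fields. We use a curve instead.

\begin{lm}\label{keyZ} Lemma \ref{key} holds for $\La=\bZ$ and $d=2$.
\end{lm}
\begin{proof}
Let $N\in\cP$ and put $F_0=N[2]$. Applying Lemma \ref{top} three times, we get distinguished triangles
$$F_{i+1}\to M(X_i)\to F_i\to F_{i+1}[1]\qquad(i=0,1,2),$$
in which the $X_i$ are smooth affine varieties of dimension at most $2$ and all the $F_i$ are connective objects of $\cD_2(\bZ)$. Let $Z\subset X_2$ be a finite set of closed points which meets every connected component. Then $H_0(M(Z))\to H_0(F_2)$ is surjective.

The composition $M(Z)\to F_2\to M(X_1)$ is given by a zero-cycle on $Z\times X_1$. Let $Z'\subset X_1$ be the image of its support. We choose a smooth closed subvariety $C\subset X_1$ of dimension at most $1$, containing $Z'$, such that $C(\bC)\to X_1(\bC)$ is bijective on $H_0$ and surjective on $H_1$. To do so, keep the components of $X_1$ of dimension at most $1$. For a component of dimension $2$, take a smooth projective compactification with normal crossing boundary. By Bertini's theorem it has a smooth hypersurface section of large degree which passes through the points of $Z'$ on that component and is transversal to the boundary. The affine part of this section has the required properties, by the Lefschetz theorem for quasi-projective varieties (\cite{gm}, Part II, \S 5.1).

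The morphism $M(Z)\to M(X_1)$ factors through $M(C)$. Put $R=\cone(M(Z)\to M(C))$ and choose a morphism of distinguished triangles
$$
\begin{matrix}
M(Z)&\longrightarrow&M(C)&\longrightarrow&R\\
\big\downarrow&&\big\downarrow&&\big\downarrow\\
F_2&\longrightarrow&M(X_1)&\longrightarrow&F_1 .
\end{matrix}
$$
By the five lemma, $R\to F_1$ is bijective on $H_0$ and surjective on $H_1$. So its cone $G$ is a connective motive with $H_j(G)=0$ for $j<2$. In other words, $G[-2]\in\cP$.

Let $S$ be the cone of the composition $R\to F_1\to M(X_0)$, and put $A=S[-2]$. The octahedron axiom gives a distinguished triangle
$$G[-2]\to A\to N\to G[-1].$$
Hence $A\in\cP$. Moreover, $A$ is an iterated extension of $M(Z)$, $M(C)[-1]$ and $M(X_0)[-2]$, all of which lie in $\cQ$ by Lemma \ref{examples}. So $A\in\cE_2(\bZ)$.
\end{proof}

Corollary \ref{cor} was a formal consequence of Lemmas \ref{examples} and \ref{key}, so it holds for $\cE_2(\bZ)$. Together with Lemma \ref{vanish}(1), this gives all of part (1) except the statement on negative degrees. Reduction modulo $m$ commutes with $D$ and preserves (\ref{pos}), so it takes $\cE_2(\bZ)$ to $\cE_2$. By adjunction and Lemma \ref{vanish}(2), we get
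$$\Hom(A,B\otimes\bZ/m\,[i])=0\qquad\text{for } A,B\in\cE_2(\bZ),\ i<0 .$$
Hence multiplication by any $m\geq 2$ is bijective on $\Hom(A,B[i])$ for $i<0$. This proves (1).

Under the hypothesis of (2), the images of $A$ and $B$ in $DM_{gm}(k,\bQ)$ lie in the heart of the $t$-structure, because their realizations are concentrated in degree $0$. So $\Hom(A,B[i])\otimes\bQ=0$ for $i<0$, and by (1) the group $\Hom(A,B[i])$ itself is zero. The part of the proof of Theorem \ref{bounded} that follows Lemma \ref{recog} now applies without change.

\end{document}
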